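# The two-dimensional Peskin problem below critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Stokes immersed boundary problem for every absolutely continuous monotone parametrization of an arbitrary $C^1$ Jordan curve. The string need not be well-stretched or have finite energy. The solution is smooth for $t>0$ and satisfies $|X''/X'|\le C/t$ with an absolute constant. It is global under the shape condition of Tong and Wei. We also solve the circular case by conformal welding and deduce that uniqueness fails just below critical regularity.

## 1. Introduction

A closed Hookean string $X(\cdot,t):\mathbb T=\mathbb R/2\pi\mathbb Z\to\mathbb C$ in a planar Stokes flow moves by
$$
X_t=\int_{\mathbb T}G(\Delta)\tilde X''\,d\tilde s=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{\mathbb T}\operatorname{Re}\Big[\frac{\tilde X'^2}{\Delta^2}\Big]\Delta\,d\tilde s. \tag{1}
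$$
A tilde denotes evaluation at $\tilde s$. Here $\Delta=\tilde X-X$ and $4\pi G(z)=-\log|z|\,I+z\otimes z/|z|^2$. The string is *well-stretched* if $|\Delta|\ge c|s-\tilde s|$ for some $c>0$. The scaling-critical spaces include $W^{1,\infty}$ and $H^{3/2}$, so the energy space $H^1$ is supercritical. Put
$$
\Phi=\arg\big(X'\tilde X'/\Delta^2\big),\qquad \Phi_*=\operatorname{ess\,sup}|\Phi|.
$$
The number $\Phi_*$ depends only on the image curve. For a rectifiable curve we compute it in the arclength parametrization.

### Previous results

- **Subcritical data.** Lin and Tong [LT] proved local well-posedness for well-stretched $H^{5/2}$ data. They also proved global existence and exponential convergence near equilibrium. Mori, Rodenberg and Spirn [MRS] independently did this in the little Hölder spaces $h^{1,\delta}$.
- **Critical data.** Well-posedness for well-stretched data is known in the Wiener algebra near equilibrium [GMS], in $\dot B^{3/2}_{2,1}$ [CS], and in the closure of $C^2$ in $\dot B^1_{\infty,\infty}$ [CN]. Perturbative results in Lipschitz-type classes, including small corners, are in [GH, CHN].
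- **Global solutions.** Tong and Wei [TW] proved global existence for well-stretched $h^{1,\delta}$ data with $\Phi_*<\pi/4$. They left open whether the regularity assumed of $|X_0'|$ can be weakened.
- **Supercritical data.** To my knowledge, existence was known only for exactly straight [T] or exactly circular [TW] strings of finite energy, where (1) reduces to a scalar equation. Uniqueness of weak solutions of that equation is left open in [T].

### New results

A *string* is a map $X_0=\gamma\circ\ell$ of the following kind. The map $\gamma$ is the counterclockwise arclength parametrization of a Jordan curve $\Gamma_0$ of finite length $L$. The function $\ell$ is absolutely continuous and nondecreasing, with $\ell(s+2\pi)=\ell(s)+L$. Thus $\rho_0=|X_0'|=\ell'$ is an arbitrary nonnegative function with integral $L$. It may be unbounded, and it may vanish on intervals.

A rectifiable Jordan curve is *$(\varepsilon,r)$-flat* if, outside a null set, the oriented tangents at any two points at Euclidean distance at most $r$ make an angle at most $\varepsilon$. Every $C^1$ Jordan curve is $(\varepsilon,r)$-flat for some $r>0$. So is every piecewise $C^1$ Jordan curve whose corners turn by less than $\varepsilon$.

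A *solution* on $[0,T]$ is a map $X\in C([0,T];W^{1,1})$ that belongs to $C^1((0,T];C^k)$ for all $k$, and that is well-stretched and satisfies (1) at each $t>0$.

**Theorem 1.** There are absolute constants $\varepsilon_0,c_0,C>0$ with the following property. Let $X_0$ be a string whose curve is $(\varepsilon_0,r)$-flat, and let $T>0$ satisfy
$$
\int_{\mathbb T}\min\Big\{\frac{\rho_0}{r},\frac{T\rho_0^2}{r^2}\Big\}\,ds\le c_0. \tag{2}
$$
By dominated convergence, (2) holds for all small $T$.

(a) There is a solution on $[0,T]$ with $X(0)=X_0$ and $\|X''/X'\|_{L^\infty}\le C/t$.

(b) If $X_0\in W^{1,p}$ with $1\le p\le\infty$, then $\|X'(t)\|_p\le2\|X_0'\|_p$. For $p<\infty$ we have $X\in C([0,T];W^{1,p})$. For $p=2$ one may take $T=c_0r^2/\|X_0'\|_2^2$, and the energy identity holds from $t=0$.

(c) If $\Phi_*(\Gamma_0)<\pi/4$, the solution is global. It converges exponentially in $H^2$ to a uniformly parametrized circle.

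Theorem 1 lowers the regularity required for existence in [LT] from $H^{5/2}$ to $W^{1,1}$ and removes the well-stretched hypothesis. Part (c) does the same for the global theorem of [TW]. The proof also shows that stretching alone cannot cause a singularity.

**Corollary 2.** Suppose a smooth solution has finite maximal time $T_*$. If its curve at time $t$ is $(\varepsilon_0,r)$-flat, then $r\le C\|X'(t)\|_2\sqrt{T_*-t}$.

Uniqueness cannot be added to Theorem 1.

**Theorem 3.**

(a) Let $2\le p<\infty$ and $\sigma<3/2$. There is a well-stretched parametrization $X_0\in W^{1,p}\cap H^\sigma$ of the unit circle from which uncountably many global solutions start. They lie in $C([0,\infty);W^{1,p})$, are uniformly well-stretched, and satisfy the energy identity from $t=0$.

(b) For every $k\ge1$ there is an injective $X_0\in C^k$, with $X_0'$ vanishing at only two points, from which uncountably many uniformly Lipschitz global solutions start.

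(c) A bi-Lipschitz parametrization of the unit circle has at most one solution of the form $c(t)+e^{i\theta(s,t)}$.

Global regularity for arbitrary shapes is not settled here. Theorem 1 also does not cover every datum in [CN], since those curves need not be flat in our sense.

## 2. Preliminaries

Write $X'=\rho\tau=\rho e^{i\alpha}$ and $\Delta=|\Delta|e^{i\beta}$, so that $\Phi=\alpha+\tilde\alpha-2\beta$. Only $\beta$ modulo $\pi$ will matter. Let $x,y$ be the arclength coordinates of $X,\tilde X$ on $\Gamma_t=X(\mathbb T,t)$, so that $dx=\rho\,ds$. Let $\kappa=\alpha_x$ be the curvature. Set
$$
Z=\frac{X''}{X'}=\rho_x+i\rho\kappa,\qquad E=\int\rho^2ds=\int\rho\,dx,\qquad \mathcal E(t)=\int_0^tE.
$$
We use three known facts.

**(F1)** [MRS, §1] Well-stretched data in $h^{1,1/2}$ have a unique maximal well-stretched solution in $C([0,T_*);C^{1,1/2})$, which we call *classical*. On compact time intervals it depends continuously on the data. It lies in $C^1((0,T_*);C^k)$ for all $k$ and satisfies $E'=-2\|\nabla u\|_2^2$, where $u$ is the fluid velocity. If $T_*<\infty$, the ratio of $\|X'\|_{C^{1/2}}$ to the well-stretched constant tends to infinity as $t\to T_*$.

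**(F2)** [TW, Theorem 1.1] If $\Phi_*<\pi/4$ initially, the classical solution is global and $\Phi_*$ is nonincreasing. The solution converges exponentially in $H^2$ to a uniformly parametrized circle.

**(F3)** [TW, §§2.2–2.3] Smooth solutions satisfy
$$
\alpha_t=\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{\tilde\rho^2}{|\Delta|^2}\cos(2\tilde\alpha+\alpha-3\beta)\sin(\beta-\alpha)\,d\tilde s, \tag{3}
$$
$$
\rho_t=\frac1{4\pi}\,\mathrm{p.v.}\!\int\frac{\rho\tilde\rho}{|\Delta|^2}\big(\tilde\rho\cos2\Phi-\rho\cos\Phi\big)\,d\tilde s. \tag{4}
$$

**Lemma 4.** Let $\Gamma$ be a smooth $(\varepsilon',R)$-flat Jordan curve with $\varepsilon'\le1/10$. Suppose it passes through $0$ with tangent $1$. Then $\Gamma\cap\overline B(0,R/4)$ is a single arc of a graph $\xi+ih(\xi)$ with $|h'|\le\tan\varepsilon'$. Its endpoints lie on $|z|=R/4$, on opposite sides of $\xi=0$.

*Proof.* From any point of $\Gamma\cap\overline B(0,R/4)$, flatness lets us follow $\Gamma$ as such a graph over $|\xi|\le R/2$. This graph has $|h|<R/2$ and is oriented from left to right.

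Suppose there were two such graphs. Then some segment of the imaginary axis would join two consecutive crossings of $\Gamma$ with the same orientation. That segment would lie both inside and outside $\Gamma$, which is impossible. Finally, $\xi^2+h(\xi)^2$ increases with $|\xi|$ on the graph through $0$. ∎

On a $(6\varepsilon,1/2)$-flat curve, call two points *near* if $|\Delta|\le1/8$. The points near a given point form an arc extending at least $1/8$ in each direction. On this arc,
$$
|\Delta|\le|x-y|\le2|\Delta|,\qquad|\Phi|\le18\varepsilon. \tag{5}
$$

## 3. A priori estimates

We will fix three absolute constants in this order: a large $B$, a small $\varepsilon=\varepsilon_0$, and a small $c_1$. Until each is fixed, the constants $C,c$ do not depend on it. Define
$$
m(\lambda)=\int\min\{\rho_0,\rho_0^2/\lambda\}\,ds.
$$

**Proposition 5.** Let $X$ be a classical solution with smooth data. Suppose $\Gamma_0$ is $(\varepsilon,1)$-flat and $m(1/T)\le c_1$. Then $T_*>T$, and the following hold for $0<t\le T$.

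(i) $\Gamma_t$ is $(6\varepsilon,1/2)$-flat and lies within distance $1/20$ of $\Gamma_0$.

(ii) For every smooth convex nondecreasing $\Psi$ on $(0,\infty)$,
$$
\int\Psi(\mu_t\rho)\,ds\le\int\Psi(\rho_0)\,ds,\qquad\text{where }\mu_t=e^{-Cm(1/t)}\ge\tfrac12.
$$

(iii) $|Z|\le C/t$.

(iv) If $\varphi\ge0$ is bounded and Lipschitz on $\mathbb T\times\mathbb C$, and $t\le1/\lambda\le T$, then
$$
\int\varphi(s,X)\rho\,ds\le\int\varphi(s,X_0)\rho_0\,ds+C_{\varphi,L}\big(m(\lambda)+\sqrt{\lambda t}\big).
$$
Here $C_{\varphi,L}$ depends only on $\varphi$ and an upper bound for $L$.

Note that $T<1$. Otherwise we would have $1/2\le L\le c_1+\sqrt{2\pi c_1}$.

### Step 1. The shape is controlled by $\mathcal E$

We claim that (i) holds as long as $\mathcal E(t)\le c_2\varepsilon$, for an absolute $c_2>0$. The idea that the shape obeys maximum principles regardless of the stretching comes from [TW]. We use a local version that applies to any shape.

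Take a smooth $\psi\ge0$ supported in $B(0,1/4)$ and equal to $1$ on $B(0,1/8)$. On $U=\{\operatorname{dist}(\cdot,\Gamma_0)<1/10\}$ define
$$
v(z)=\int_{\Gamma_0}\psi(z-\zeta)\,d\zeta,\qquad\vartheta=\arg v.
$$
By flatness and Lemma 4, $|v|\ge c$ and $|\nabla\vartheta|+|\nabla^2\vartheta|\le C$. Moreover, $\vartheta(z)$ is within $\varepsilon$ of the tangent angle at every point of $\Gamma_0\cap B(z,3/4)$. Hence $\vartheta$ differs by at most $2\varepsilon$ between points of $U$ at distance at most $1/2$.

Choose $0\le\eta\le1$ with $\|\eta\|_{C^2}\le C$, vanishing on $\Gamma_0$ and equal to $1$ at distance at least $1/20$ from $\Gamma_0$. Let
$$
M(t)=\max_s\big(|\alpha-\vartheta(X)|+\eta(X)\big).
$$
Then $M(0)\le\varepsilon$, and $M(t)\le2\varepsilon$ implies (i). It suffices to prove that $M'\le CE$ almost everywhere while $M\le2\varepsilon$.

Fix such a time and a maximum point $s$. After a reflection, assume $\alpha-\vartheta(X)\ge0$ there. Choose coordinates with $X(s)=0$ and $\alpha(s)=0$. The function $\theta=\vartheta-\eta+M$ satisfies $\theta(0)=0$, and $\tilde\alpha\le\theta(\tilde X)$ nearby. Write $\nabla\theta(0)=(a,b)$.

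For $|\xi|\le c$, the graph in Lemma 4 satisfies
$$
h'\le\tan\theta(\xi+ih)\le a\xi+bh+C\xi^2.
$$
Thus $(e^{-b\xi}h)'\le a\xi+C\xi^2$. Integrate from $0$ and divide by $\xi$. For either sign of $\xi$ this gives $h/\xi\le a\xi/2+C\xi^2$. Since $\beta=\arctan(h/\xi)$,
$$
d:=2\beta-a\xi\le C\xi^2,\qquad |d|\le C(\varepsilon+|\xi|). \tag{6}
$$
By (1) and (3),
$$
\alpha_t-\nabla\theta\cdot X_t=\frac1{4\pi}\,\mathrm{p.v.}\!\int\frac{\tilde\rho^2}{|\Delta|^2}\,\mathcal I\,d\tilde s,
$$
where on this part of the graph
$$
\begin{aligned}
\mathcal I&=2\cos(2\tilde\alpha-3\beta)\sin\beta-\cos(2\tilde\alpha-2\beta)(a\xi+bh)\\
&=\cos(2\tilde\alpha-2\beta)\,d+O(d^2+\xi^2).
\end{aligned}
$$
We used $|h|\le2|\beta\xi|$ and $\beta^2\le C(d^2+\xi^2)$.

The last cosine is at least $1/2$. If $d\le0$, the linear term absorbs $O(d^2)$, provided $\varepsilon$ and $c$ are small. If $d>0$, we use $d\le C\xi^2$ from (6). In both cases $\mathcal I\le C|\Delta|^2$.

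On the rest of the curve $|\Delta|\ge c$, so the integrand is at most $C\tilde\rho^2$ there too. Hence $M'\le CE$, and the claim follows.

### Step 2. A bound for $\mathcal E$

We work at times $t<\min\{T,T_*\}$ with $\mathcal E(t)\le c_2\varepsilon$. Define the symmetric nonnegative kernel
$$
K=\frac{\rho\tilde\rho\cos2\Phi}{4\pi|\Delta|^2}\,\mathbf 1_{\rm near}.
$$
By (5), $K\,ds\,d\tilde s$ is comparable to $|x-y|^{-2}dx\,dy$ on near pairs.

In (4) we have $\cos\Phi\ge\cos2\Phi$ on the near arc. On the complementary arc, the first term of (4) contributes at most $C_1E\rho$. The second term contributes a nonpositive amount, because
$$
\int_{\rm far}\frac{\rho\tilde\rho\cos\Phi}{|\Delta|^2}\,d\tilde s=\operatorname{Re}\int_{\rm far}\frac{X'\tilde X'}{\Delta^2}\,d\tilde s=\operatorname{Re}\Big(\frac{X'}{\Delta_+}-\frac{X'}{\Delta_-}\Big)>0.
$$
Here $\Delta_\pm$ are the chords to the forward and backward ends of the near arc. Therefore $g=e^{-C_1\mathcal E}\rho$ satisfies $\rho/2\le g\le\rho$ and
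$$
g_t\le\mathrm{p.v.}\!\int K(\tilde g-g)\,d\tilde s. \tag{7}
$$
By symmetry of $K$, the integral $\int\Psi(g)\,ds$ is nonincreasing for every $\Psi$ as in (ii). In particular $\Gamma_t$ has length at most $2L$. Convex entropies were used for straight strings in [T].

For $\lambda\ge1/T$, take
$$
\Psi_\lambda(g)=g-\lambda\log(1+g/\lambda),\qquad\omega=1-\Psi_\lambda'(g)=\frac\lambda{\lambda+g}.
$$
Then $\frac14\min\{g,g^2/\lambda\}\le\Psi_\lambda(g)\le\min\{g,g^2/\lambda\}$. So (7) gives
$$
\frac14\int\min\{g,g^2/\lambda\}\,ds+\int_0^tD_\lambda\le m(\lambda), \tag{8}
$$
where
$$
D_\lambda=\frac12\iint K(\tilde g-g)(\omega-\tilde\omega)\,ds\,d\tilde s\ \ge\ c\iint_{\text{near},\ \tilde\omega\le\omega/2}\frac{\omega\tilde g}{|x-y|^2}\,dx\,dy. \tag{9}
$$
The last inequality holds because the first integrand is nonnegative, and $\tilde\omega\le\omega/2$ implies $\tilde g\ge2g$. From (8),
$$
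\text{the set }\{g>\lambda\}\text{ has arclength at most }8m(\lambda)\le8c_1. \tag{10}
$$

Consequently the near arc of any point contains a set of length at least $1/8$ on which $g\le\lambda$, that is, $\omega\ge1/2$. If $\tilde g\ge3\lambda$, then $\tilde\omega\le1/4$. Thus (9) gives $\int_{\{g\ge3\lambda\}}g\,dx\le CD_\lambda$. Using (8) on the remaining set, we obtain
$$
E\le C\lambda m(\lambda)+CD_\lambda.
$$
Integrate over $[0,t]$ with $\lambda=1/t$:
$$
\mathcal E(t)\le Cm(1/t)\le Cc_1. \tag{11}
$$
We require $Cc_1<c_2\varepsilon$. A continuity argument now proves (i), (ii) and (8)–(11) for all $t<\min\{T,T_*\}$.

### Step 3. A maximum principle for $X''/X'$

We confine $Z$ to a shrinking lens
$$
\mathcal L_N=\{Z:\ |Z+iN|\le\sqrt2N,\ |Z-iN|\le\sqrt2N\}\subset\{|Z|\le N\}.
$$
Write $\langle\cdot,\cdot\rangle$ for the real inner product on $\mathbb C$.

**Lemma 6.** For suitable absolute $B$ and $\varepsilon$ the following holds. Suppose $\Gamma_t$ is $(6\varepsilon,1/2)$-flat and $Z\in\mathcal L_N$ everywhere. Suppose that at some $s$ we have $|Z\pm iN|=\sqrt2N$ for one choice of sign, and $\rho\le N/(16B)$. Let $\nu=(Z(s)\pm iN)/(\sqrt2N)$. Then
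$$
\langle\nu,Z_t(s)\rangle\le-cN^2+CEN.
$$

*Proof.* By reflection we may take the plus sign. Let $z(x)$ be the arclength parametrization, with $x=0$ at $s$ and $\tau(0)=1$. For a real function $f$ on the curve put
$$
U[f](x)=\int G\big(z(y)-z(x)\big)(f\tau)_y\,dy,\qquad\mathcal M[f]=\partial_x\big(\bar\tau\,\partial_xU[f]\big)\big|_{x=0}.
$$
Since $X_t=U[\rho]$ and $Z=\partial_s\log X'$, we have $Z_t(s)=\rho(s)\mathcal M[\rho]$.

*Normalization.* Multiply lengths by $N/\rho(s)$ and the function $\rho$ by $1/\rho(s)$. This divides $Z=\rho_x+i\rho\kappa$ by $N$, and it divides $\rho\mathcal M[\rho]$ by $N^2$. Now $N=\rho(0)=1$, and the near arc contains $|y|\le2B$. Also $|Z|\le1$, so $|\rho(y)-1|\le|y|$.

Write $Z_0=Z(0)=q_0+i\kappa_0$ and $\nu=\nu_1+i\nu_2$. Then
$$
\kappa_0\ge0,\qquad q_0^2+(1+\kappa_0)^2=2,\qquad\nu_2\ge|\nu_1|.
$$
Since $|Z(y)+i|\le|Z_0+i|=\sqrt2$,
$$
\langle\nu,Z(y)-Z_0\rangle\le-\tfrac13|Z(y)-Z_0|^2. \tag{12}
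$$

*A lower bound for the dissipation.* This part is in the spirit of the nonlinear maximum principle of [CV]. Set
$$
\mathcal D=\int_{-B}^B\frac{|Z-Z_0|^2}{y^2}\,dy,\qquad d=\sqrt{1+\mathcal D},\qquad\delta=\varepsilon^{2/3}.
$$
By Cauchy–Schwarz, the integral of $|Z-Z_0|$ between $0$ and $y$ is at most $|y|^{3/2}\sqrt{\mathcal D}$ when $|y|\le B$. For $|y|\le1/2$ we have $|\kappa|\le2$ and $|\kappa-\kappa_0|\le2|Z-Z_0|+2|y|$. Hence
$$
\alpha(y)=\kappa_0y+O(d|y|^{3/2})\qquad(|y|\le1/2). \tag{13}
$$
Taking $y=\delta$ and using $|\alpha|\le6\varepsilon$ gives
$$
\kappa_0\le C\varepsilon^{1/3}d. \tag{14}
$$
If $\mathcal D\le1$, it follows that $|q_0|\ge1/2$. At $y=-4\operatorname{sgn}q_0$ we then have $0<\rho(y)\le1-2+8\sqrt{\mathcal D}$. So in every case
$$
\mathcal D\ge1/64. \tag{15}
$$

*The inner part.* Take a smooth cutoff $0\le\chi\le1$ equal to $1$ on $[-B,B]$, supported in $[-2B,2B]$, with $|\chi'|\le2/B$. Then $(\chi\rho\tau)_y=F\tau$, where $F=\chi Z+\chi'\rho$ satisfies $|F|\le C$.

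Let $Q=(z(y)-z(x))/(y-x)$. Then
$$
G(z(y)-z(x))=-\frac{\log|y-x|}{4\pi}I+G(Q).
$$
At $x=0$ we have
$$
Q_x=\frac{Q-1}y,\qquad Q_{xx}=\frac{2(Q-1)}{y^2}-\frac{i\kappa_0}y,\qquad\mathcal M=U_{xx}-i\kappa_0U_x.
$$
It follows that
$$
4\pi\mathcal M[\chi\rho]=\mathrm{p.v.}\!\int_{\mathbb R}\frac{F-Z_0}{y^2}\,dy+\mathrm{p.v.}\!\int\frac{A_1F}{y^2}\,dy+\kappa_0\,\mathrm{p.v.}\!\int\frac{A_2F}{y}\,dy, \tag{16}
$$
where the real-linear maps $A_1,A_2$ are
$$
\begin{aligned}
A_1F&=(\tau-1)F+4\pi\big(2DG(Q)[Q-1]+D^2G(Q)[Q-1,Q-1]\big)(\tau F),\\
A_2F&=-i\tau F-4\pi\big(DG(Q)[i]+i\,DG(Q)[Q-1]\big)(\tau F).
\end{aligned}
$$
They are smooth functions of $(\tau(y),Q)$ near $(1,1)$, and $A_1$ vanishes at $(1,1)$. We estimate the three terms of (16).

- By (12), the $\nu$-component of the first is at most $-\mathcal D/3+C/B$.
- In the second, $A_1=O(\varepsilon)$, so the region $|y|>\delta$ contributes $O(\varepsilon/\delta)$. For $|y|<\delta$, (13) gives $A_1=\kappa_0yA_0+O(d|y|^{3/2})$ with a fixed matrix $A_0$. Since $\big|\mathrm{p.v.}\int_{-\delta}^\delta Z\,dy/y\big|\le\sqrt{2\delta\mathcal D}$, this region contributes $O(d\sqrt\delta)$. The total is $O(\varepsilon^{1/3}d)$.
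- In the third, $A_2$ is bounded and equals $A_2(1,1)+O(|y|)$, so the integral is $O(d+\log B)$. By (14), the term is $O(\varepsilon^{1/3}d^2\log B)$.

*The outer part.* The function $f=(1-\chi)\rho\ge0$ vanishes near $0$. For small $x$, integration by parts gives $4\pi U[f]=\int\tilde f\operatorname{Re}[\tilde\tau^2/\Delta^2]\Delta\,dy$. Differentiating,
$$
4\pi\bar\tau\,\partial_xU[f]=\int\frac{\tilde f}{|\Delta|^2}\big(i\sin(2\tilde\alpha-2\beta)+e^{-2i\Phi}\big)\,dy.
$$
Differentiating once more,
$$
4\pi\mathcal M[f]=\int\frac{\tilde f}{|\Delta|^2}\big(-2i\kappa_0e^{-2i\Phi}+O(|\Delta|^{-1})\big)\,dy.
$$
On the near arc,
$$
\langle\nu,-ie^{-2i\Phi}\rangle=-\nu_1\sin2\Phi-\nu_2\cos2\Phi\le0.
$$
This sign is the reason for using a lens. The remainder on the near arc is at most $C\int_B^\infty(1+y)y^{-3}dy\le C/B$. In the original variables, the points that are not near contribute at most $CE(\rho|\kappa|+\rho)\le CEN$ to $|Z_t|$.

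Altogether, in the original variables,
$$
4\pi\langle\nu,Z_t\rangle\le N^2\Big(-\frac{\mathcal D}3+\frac CB+C\varepsilon^{1/3}(1+\mathcal D)\log B\Big)+CEN.
$$
By (15), we can fix $B$ large and then $\varepsilon$ small so that the bracket is at most $-\mathcal D/6\le-1/384$. ∎

We now prove (iii). Require also $8c_1<1/(16B)$. For $t>t_0>0$ let
$$
N(t)=\frac{C_2}{t-t_0}\,e^{C_3\mathcal E(t)},\qquad C_2\ge64B.
$$
For $t$ close to $t_0$, $Z$ lies in the interior of $\mathcal L_{N(t)}$. Suppose it first touches the boundary at $(s,t)$, with $t<\min\{T,T_*\}$.

We must have $\rho(s)\le N/(16B)$. Otherwise $|\rho_x|\le N$ would give $g>N/(64B)\ge1/T$ on an arc of length $1/(16B)$, contradicting (10). So Lemma 6 applies.

On the other hand, $\partial_t(|Z\pm iN|-\sqrt2N)\ge0$ at the first contact. Therefore
$$
\langle\nu,Z_t\rangle\ge(\sqrt2-|\nu_2|)N'\ge-\frac{N^2}{C_2}+\frac{C_3}3EN.
$$
This contradicts Lemma 6 when $C_2,C_3$ are large. Letting $t_0\downarrow0$ and using (11) proves (iii) for $t<\min\{T,T_*\}$.

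For $t\ge t_0$ we now have $|\partial_s\log\rho|\le C/t_0$ and $1/4\le\int\rho\,ds\le2L$. So $\rho$ is bounded above and below. Together with (iii) and (5), this gives
$$
\|X'\|_{C^1}\le C(t_0,L),\qquad|\Delta|\ge c(t_0,L)|s-\tilde s|. \tag{17}
$$
By (F1), $T_*>T$. By continuity, the estimates also hold at $t=T$.

### Step 4. Proof of (iv)

In this step constants may depend on $\varphi$ and $L$. Abbreviate $\varphi=\varphi(s,X(s,t))$. The derivative of $g\omega$ with respect to $g$ is $\omega^2$, so (7) gives
$$
\frac d{dt}\int\varphi\,g\omega\,ds\le C\int|X_t|\,\omega\,dx-\iint_{\tilde g>g}K(\tilde g-g)(\tilde\varphi\tilde\omega^2-\varphi\omega^2)\,ds\,d\tilde s. \tag{18}
$$

In the double integral write
$$
\tilde\varphi\tilde\omega^2-\varphi\omega^2=\varphi(\tilde\omega^2-\omega^2)+(\tilde\varphi-\varphi)\tilde\omega^2.
$$
The first summand contributes at most $CD_\lambda$. For the second, $g\omega\le\lambda$ and (iii) give
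$$
(\tilde g-g)\tilde\omega^2\le\min\{\lambda,C|x-y|/t\}\le C\sqrt{\lambda|x-y|/t}.
$$
The total variation of $\varphi$ along the curve is at most $C$, so $\int|\varphi(x+h)-\varphi(x)|\,dx\le C|h|$. The second summand therefore contributes at most $C\int_0^1\sqrt{\lambda h/t}\,dh/h\le C\sqrt{\lambda/t}$.

We turn to the velocity term. For $|\tilde s-s|\le ct$, (iii) shows that the last integrand in (1) equals $X'(s)/(\tilde s-s)+O(\rho/t)$. Hence
$$
\int|X_t|\,\omega\,dx\le CE+\iint_{|\tilde s-s|>ct}\frac{\omega\tilde\rho}{|\Delta|}\,dx\,dy.
$$
In this region $\tilde\rho\le C|x-y|/t$, because $\rho$ is comparable to $\tilde\rho$ within distance $ct$ of $\tilde s$. There are three kinds of pairs.

- Pairs that are not near contribute at most $CE$.
- Near pairs with $\tilde\omega\le\omega/2$ contribute at most $CD_\lambda$, by (9).
- The other near pairs satisfy $\omega\tilde\rho\le\min\{4\lambda,C|x-y|/t\}$, and contribute at most $C\sqrt{\lambda/t}$.

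So the right side of (18) is at most $C(E+D_\lambda+\sqrt{\lambda/t})$. Integrate in time using (8) and (11). The same two bounds give
$$
\int(\rho-g\omega)\,ds=\int(\rho-g)\,ds+\int\frac{g^2}{\lambda+g}\,ds\le Cm(\lambda).
$$
This proves (iv) and completes the proof of Proposition 5. ∎

*Proof of Corollary 2.* Equation (1) is invariant under $X\mapsto X/r$. Apply Proposition 5 starting at time $t$, with $T=c_1r^2/E(t)$. It gives $T_*-t>c_1r^2/E(t)$. ∎

## 4. Proof of Theorem 1

Dilate so that $r=2$, and put $c_0=c_1/5$. Then (2) gives $m(1/T)<c_1$.

**Approximation.** Let $\gamma_n$ be mollifications of $\gamma$ by nonnegative kernels with shrinking supports. Averaging preserves convex cones. So $\cos\varepsilon_0\le|\gamma_n'|\le1$, and $\gamma_n$ is injective on parameter intervals of length $1$. By uniform convergence, $\gamma_n$ is a smooth $(\varepsilon_0,1)$-flat Jordan curve for large $n$.

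Let $\ell_n$ be the convolution of $\ell$ with the heat kernel at time $1/n$. Then $\ell_n'>0$ and $\ell_n'\to\rho_0$ in $L^1$. The data $X_0^n=\gamma_n\circ\ell_n$ are smooth and well-stretched. They converge uniformly to $X_0$, and $\rho_0^n\le\ell_n'$. Hence $\limsup m_n(\lambda)\le m(\lambda)$ for each $\lambda$. Jensen's inequality gives $\int\Psi(\rho_0^n)\le\int\Psi(\rho_0)$ for convex nondecreasing $\Psi$.

For large $n$, Proposition 5 applies to the classical solutions $X^n$ on $[0,T]$. By (i), (17) and (1), $X^n$ is bounded in $C^2$ and $X^n_t$ is bounded on each $[t_0,T]$. A subsequence converges in $C([t_0,T];C^{1,1/2})$ for every $t_0>0$.

By (F1) and (17), the limit $X$ is a classical solution on each $[t_0,T]$. It stays in a bounded set and has length at least $1/4$. It satisfies (ii)–(iv) with the data $X_0$.

**The initial value.** Applying (ii) with $\Psi=\Psi_\lambda$ shows that the functions $\rho(t)$ are uniformly integrable. So any sequence $t_j\to0$ has a subsequence along which $X(t_j)\to Y$ uniformly and $\rho(t_j)\rightharpoonup\bar\rho$ in $L^1$. We have $|Y'|\le\bar\rho$ and $\int\bar\rho\ge1/4$.

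In (iv), let $t_j\to0$ and then $\lambda\to\infty$:
$$
\int\varphi(s,Y)\bar\rho\,ds\le\int\varphi(s,X_0)\rho_0\,ds.
$$
By approximation this holds for all continuous $\varphi\ge0$. Taking $\varphi=\varphi(s)$ gives $\bar\rho\le\rho_0$. Taking $\varphi=|z-X_0(s)|$ gives $Y=X_0$ on the support $\Sigma$ of $\bar\rho\,ds$.

On a component $(s_1,s_2)$ of $\mathbb T\setminus\Sigma$, the map $Y$ is constant. So $X_0(s_1)=X_0(s_2)$. Since $\gamma$ is injective, $\int_{s_1}^{s_2}\rho_0$ is $0$ or $L$. The value $L$ would force $\bar\rho\equiv0$, because $\bar\rho\le\rho_0$. So $X_0$ is also constant on this component, and $Y=X_0$ everywhere.

Thus, as $t\to0$, we have $X(t)\to X_0$ uniformly and $v_t:=\mu_tX'(t)\rightharpoonup X_0'$ in $L^1$.

**Strong convergence.** The function $J(v)=\Psi_1(|v|)$ is strictly convex on $\mathbb C$ and has bounded gradient. By (ii) and weak convergence, the nonnegative functions
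$$
J(v_t)-J(X_0')-\langle\nabla J(X_0'),v_t-X_0'\rangle
$$
tend to $0$ in $L^1$. Hence $v_t\to X_0'$ in measure. Uniform integrability gives convergence in $L^1$. Since $\mu_t\to1$, this proves (a).

Taking $\Psi(g)=g^p$ in (ii) gives $\|v_t\|_p\le\|X_0'\|_p$, and the case $p=\infty$ follows by a limit. For $1<p<\infty$, this bound and weak convergence give strong convergence in $L^p$. For $p=2$, the energy identity of (F1) therefore extends to $t=0$. This proves (b).

**Global existence.** On $\gamma_n$, pairs at parameter distance at most $1/2$ have $|\Phi|\le2\varepsilon_0$. For the other pairs, the chord directions converge uniformly to those of $\gamma$. Moreover, $\gamma_n'(x)\gamma_n'(y)$ is an average of products $\gamma'(x_1)\gamma'(y_1)$ with $(x_1,y_1)$ close to $(x,y)$. Therefore
$$
\limsup_n\Phi_*(\gamma_n)\le\max\{\Phi_*(\Gamma_0),2\varepsilon_0\}<\pi/4.
$$
By (F2), the same bound holds for $X^n(T)$. By $C^1$ convergence it holds for $X(T)$. Applying (F2) from time $T$ proves (c). ∎

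## 5. Circular strings and the proof of Theorem 3

### A solution formula

Let $X=c(t)+e^{i\theta(s,t)}$, so that $\rho=\theta_s$. The last integrand in (1) equals
$$
\frac{\tilde\rho^2}2\Big(ie^{i\theta}\cot\frac{\tilde\theta-\theta}2-e^{i\tilde\theta}\Big).
$$
So, as observed in [TW], $X$ solves (1) if
$$
\theta_t=-\tfrac14H\rho,\qquad c'=-\frac1{8\pi}\int e^{i\theta}\rho^2\,ds. \tag{19}
$$
Here $H$ is the periodic Hilbert transform in the variable $\theta$. On a circle $\Phi=0$. By (4) and symmetry, $\int\Psi(\rho)\,ds$ is then nonincreasing for every convex $\Psi$.

Let $\mathbb D$ be the unit disc and $\mathbb D^*=\widehat{\mathbb C}\setminus\overline{\mathbb D}$. We use standard facts on conformal maps, for which see [P].

**Lemma 7.** Let $f_+:\mathbb D\to\widehat{\mathbb C}$ and $f_-:\mathbb D^*\to\widehat{\mathbb C}$ be univalent with disjoint images. For $t>0$ let $\Omega_t$ be the complement of $f_-(\{|\zeta|\ge e^{t/4}\}\cup\{\infty\})$. Let $F_t:\Omega_t\to\mathbb D$ be the conformal map with $F_t(f_+(0))=0$ and $(F_t\circ f_+)'(0)>0$. Then
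$$
e^{i\theta(s,t)}=F_t\big(f_-(e^{is+t/4})\big) \tag{20}
$$
defines a smooth solution of the first equation in (19) for $t>0$, with $\theta_s>0$.

*Proof.* The boundaries $\partial\Omega_t$ are analytic Jordan curves depending analytically on $t$. So $F_t(z)$ is smooth in $(z,t)$ up to the boundary, and (20) is an orientation-preserving circle diffeomorphism.

As in Loewner's theory, $P=(\partial_tF_t/F_t)\circ F_t^{-1}$ is holomorphic in $\mathbb D$ and $P(0)$ is real. Differentiating the logarithm of (20) gives
$$
i\theta_t=P(e^{i\theta})+\theta_s/4.
$$
Thus $\operatorname{Re}P=-\rho/4$ on the circle, and $\theta_t=\operatorname{Im}P=-H\rho/4$. ∎

### Parts (a) and (b)

For $1/2<a<b$ define a circle homeomorphism by
$$
\tan\frac{\theta_0(s)}2=\begin{cases}\tan^a(s/2),&0\le s<\pi,\\-|\tan(s/2)|^b,&-\pi<s\le0.\end{cases}
$$
Power maps with unequal exponents are Oikawa's examples of homeomorphisms that are not conformal weldings [O]. Gluing two discs by this map produces an annulus of finite modulus. We show that different embeddings of that annulus give different solutions.

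**The gluing.** Put
$$
\Lambda=b/a,\qquad y_0=\frac{\pi(1+b)}{\Lambda-1},\qquad y_1=y_0-a\pi.
$$
Then $\Lambda y_1=y_0+\pi$, so $y_1>0$. The map $\Pi(w)=\exp(2\pi i\log w/\log\Lambda)$ sends the upper half-plane onto a round annulus $\mathcal A\subset\mathbb D$. It identifies exactly the orbits of $w\mapsto\Lambda w$. So it is injective on the strip $y_1\le\operatorname{Im}w<\Lambda y_1$.

Let $\Theta(\zeta)=i(1-\zeta)/(1+\zeta)$, which sends $e^{is}$ to $\tan(s/2)$. For $0\le\eta<1/2$, the map $\iota_\eta(w)=w+\eta w^2$ is univalent near $\overline{\mathbb D}$. Using principal logarithms, define
$$
f_+=\iota_\eta\circ\Pi(\log\Theta+iy_0)\ \text{ on }\mathbb D,\qquad f_-=\iota_\eta\circ\Pi(a\log\Theta+iy_0)\ \text{ on }\mathbb D^*.
$$
These maps are univalent and have disjoint images. They continue conformally across the circle away from $\pm1$, and
$$
f_+(e^{i\theta_0(s)})=f_-(e^{is})\qquad(s\ne0,\pi). \tag{21}
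$$
Indeed, the two arguments of $\Pi$ are equal for $0<s<\pi$, and they differ by the factor $\Lambda$ for $-\pi<s<0$. Let $\theta=\theta^\eta$ be given by (20).

**The initial value.** The image under $\Pi$ of a horizontal line is a spiral accumulating on all of $\partial\mathcal A$. Hence $\partial f_+(\mathbb D)\subset\overline{f_-(\mathbb D^*)}$. So $f_+(\mathbb D)$ is a component of the interior of $\bigcap_{t>0}\Omega_t$. By Carathéodory's kernel theorem, $F_t\circ f_+\to\mathrm{id}$ locally uniformly in $\mathbb D$ as $t\to0$.

Fix $s_0\ne0,\pi$. Take a small disc $V$ containing $e^{is_0}$ and symmetric under reflection in the unit circle. Continue $f_-$ across the circle there. For small $t$, the function
$$
h_t(\zeta)=F_t\big(f_-(e^{t/4}\zeta)\big)
$$
is holomorphic on $V\cap\mathbb D$ and has modulus one on $V\cap\partial\mathbb D$. The Schwarz lemma gives $|F_t|\ge|F_1|$ for $t\le1$. So $c\le|h_t|\le1$, with $c>0$ independent of $t$.

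By reflection, the $h_t$ extend to a bounded family on $V$. They converge on $V\cap\mathbb D$ to $f_+^{-1}\circ f_-$. By Vitali's theorem they converge locally uniformly on $V$.

By (21), $e^{i\theta}\to e^{i\theta_0}$ and $\theta_s\to\theta_0'$ at every $s\ne0,\pi$. Both derivatives are nonnegative with integral $2\pi$. Scheffé's lemma therefore gives $e^{i\theta(t)}\to e^{i\theta_0}$ in $W^{1,1}$.

We can now let the initial time tend to $0$ in the entropy inequality:
$$
\int\Psi(\rho(t))\,ds\le\int\Psi(\theta_0')\,ds.
$$
This holds first for Lipschitz convex $\Psi$, and then for $\Psi(\rho)=\rho^p$ by monotone convergence. Consequently
$$
\operatorname{ess\,inf}\theta_0'\le\rho\le\operatorname{ess\,sup}\theta_0',\qquad\|\rho(t)\|_p\le\|\theta_0'\|_p. \tag{22}
$$
Since $a>1/2$, we have $\theta_0'\in L^2$. So the equation for $c$ in (19) can be integrated from $c(0)=0$. This gives a global solution $X^\eta$ with data $e^{i\theta_0}$. By (22), it is continuous at $t=0$ in $W^{1,p}$ whenever $\theta_0'\in L^p$ and $p<\infty$. In particular the energy identity holds from $t=0$.

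**The solutions are distinct.** Suppose $X^\eta(t)=X^{\eta'}(t)$ for some $t>0$. The two circles have the same centre, so the two maps (20) agree. Define a map equal to $(F_t^{\eta'})^{-1}\circ F_t^\eta$ on $\Omega_t^\eta$, and to $f_-^{\eta'}\circ(f_-^\eta)^{-1}$ on its complement.

This map is a homeomorphism of the sphere that is conformal off an analytic curve. Hence it is a Möbius map $S$. By analytic continuation, $S\circ\iota_\eta=\iota_{\eta'}$. Comparing critical points gives $\eta=\eta'$.

**Choice of exponents.** For (a), take $b=1$ and $a$ close to $1$. Then $\theta_0'=1$ on $(-\pi,0)$, and $\theta_0'=a\sin\theta_0/\sin s\ge a$ on $(0,\pi)$. By (22), all the solutions are uniformly well-stretched.

For $j=1,2$ we have $|X_0^{(j)}|\le C\operatorname{dist}(s,\{0,\pi\})^{a-j}$. This gives $X_0\in W^{1,p}$ when $p(1-a)<1$. It also gives $\|X_0'(\cdot+h)-X_0'\|_2\le C|h|^{a-1/2}$, so $X_0\in H^\sigma$ when $\sigma<a+1/2$. Both conditions hold for $a$ close to $1$.

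For (b), take $k<a<b$. Then $X_0\in C^k$, and (22) gives the uniform Lipschitz bound. ∎

### Part (c)

Let $X=c+e^{i\theta}$ be a solution with bi-Lipschitz data $h_0$, regarded as a circle homeomorphism. Let $t_n\downarrow0$ and $h_n=e^{i\theta(t_n)}$. Then $h_n\to h_0$ in $W^{1,1}$.

By classical conformal welding, $f_+^n\circ h_n=f_-^n$ on the circle. Here $f^n_\pm$ map conformally onto the two sides of a smooth Jordan curve, and $f_-^n(\zeta)=\zeta+O(1/\zeta)$. For this pair, (20) is smooth up to $t=0$ and has initial value $h_n$. By uniqueness in (F1), it equals $e^{i\theta(t_n+t)}$.

The welding curves lie in $|z|\le2$. By this and the area theorem, $f_+^n$ and $f_-^n-\zeta$ are bounded and have bounded Dirichlet integrals. Along a subsequence, $f_\pm^n\to f_\pm$ locally uniformly, and the boundary values converge in $L^2$ and almost everywhere. For continuous $\varphi$ we can pass to the limit in
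$$
\int\varphi(h_n)\,f_-^n\,|h_n'|\,ds=\int_{\partial\mathbb D}\varphi\,f_+^n\,|d\zeta|.
$$
This gives $f_-=f_+\circ h_0$ almost everywhere on the circle.

Let $\hat h$ be the radial extension of $h_0$ to $\mathbb D$, which is bi-Lipschitz. Define $W=f_+\circ\hat h$ on $\mathbb D$ and $W=f_-$ outside. The traces agree, so $W\in W^{1,2}_{\rm loc}(\mathbb C)$. Moreover,
$$
\bar\partial W=\mathbf 1_{\mathbb D}\,\frac{\bar\partial\hat h}{\partial\hat h}\,\partial W,\qquad W=\zeta+O(1/\zeta).
$$
A Beltrami equation whose coefficient has compact support and sup norm less than $1$ has exactly one such solution, and that solution is a homeomorphism [AIM, Chapter 5].

So $f_\pm$ are univalent and depend only on $h_0$. Letting $n\to\infty$ in (20) at fixed $t>0$ determines $e^{i\theta(t)}$. Equation (1) then determines $c$. ∎

## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

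[CHN] K. Chen, R. Hu, Q.-H. Nguyen, *Well-posedness for local and nonlocal quasilinear evolution equations in fluids and geometry*, arXiv:2407.05313; *Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics*, arXiv:2604.10682.

[CN] K. Chen, Q.-H. Nguyen, *The Peskin problem with $\dot B^1_{\infty,\infty}$ initial data*, arXiv:2107.13854.

[CS] S. Cameron, R. M. Strain, *Critical local well-posedness for the fully nonlinear Peskin problem*, arXiv:2112.00692.

[CV] P. Constantin, V. Vicol, *Nonlinear maximum principles for dissipative linear nonlocal operators and applications*, Geom. Funct. Anal. 22 (2012).

[GH] E. García-Juárez, S. V. Haziot, *Critical well-posedness for the 2D Peskin problem with general tension*, arXiv:2311.10157.

[GMS] E. García-Juárez, Y. Mori, R. M. Strain, *The Peskin problem with viscosity contrast*, arXiv:2009.03360.

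[LT] F.-H. Lin, J. Tong, *Solvability of the Stokes immersed boundary problem in two dimensions*, Comm. Pure Appl. Math. 72 (2019).

[MRS] Y. Mori, A. Rodenberg, D. Spirn, *Well-posedness and global behavior of the Peskin problem of an immersed elastic filament in Stokes flow*, Comm. Pure Appl. Math. 72 (2019); arXiv:1704.08392.

[O] K. Oikawa, *Welding of polygons and the type of Riemann surfaces*, Kōdai Math. Sem. Rep. 13 (1961).

[P] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[T] J. Tong, *Global solutions to the tangential Peskin problem in 2-D*, arXiv:2205.14723.

[TW] J. Tong, D. Wei, *Geometric properties of the 2-D Peskin problem*, arXiv:2304.09556.
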